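\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{proc}{Step}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon_{\mathrm{LWE}}}
\newcommand{\round}[1]{\lfloor #1\rceil}

\title{Threshold Homomorphic Encryption without Noise Flooding:\\ The Complex Shift Simulator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In lattice-based threshold homomorphic encryption, each party adds smudging noise to its decryption share. Security proofs for the standard protocol need this noise to exceed the ciphertext noise by a superpolynomial factor. Polynomial smudging is known to suffice when the leaked quantity is linear in the secrets, but homomorphic multiplication destroys linearity. We remove this obstacle with a new smudging theorem: noisy values of adaptively chosen polynomials of a secret vector can be simulated from one noisy copy of that vector, with exponentially small error and no dependence on the degree. The simulator evaluates each polynomial at a random complex point. We deduce from Ring-LWE that one-round threshold decryption for the BGV and BFV schemes is simulation secure when the smudging exceeds the noise bound by a factor $2\sqrt{\lambda nQ}$. Here $\lambda$ is the security parameter, $n$ the ring degree and $Q$ the number of decryptions, and the key is shared additively. Evaluation is unchanged, and no trusted server or extra interaction is used. The result extends to all monotone formula access structures. We also show that LWE remains hard given adaptive polynomial hints.
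\end{abstract}

\section{Introduction}

\subsection{Motivation}

Threshold homomorphic encryption lets a group compute on encrypted data while no unauthorized coalition can decrypt. In the standard decryption protocol \cite{BD10,AJL12,BGG18,MTBH21}, every party multiplies the ciphertext by its key share, adds a random \emph{smudging} term, and broadcasts the result. The shares together reveal the plaintext. They also reveal the smudged decryption noise of the ciphertext. Smudging is essential, since access to the exact noise leads to key recovery \cite{CSBB24,CCPSS24}.

The usual proof makes the smudging so large that the decryption noise becomes statistically invisible. This is called \emph{noise flooding}. It multiplies the modulus by a factor exponential in the statistical security parameter, which enlarges keys, ciphertexts and shares, and strengthens the hardness assumption.

Is polynomial smudging enough? For public-key encryption without homomorphic evaluation the answer is yes \cite{MS25,HKM26}. For homomorphic encryption the question has remained open. Cini, Guimar\~aes, Lai, Osadnik and Woo \cite[Section 2.1]{Tulva} recently isolated the property that is needed: the scheme should stay semantically secure when the adversary sees the masked decryption noise of ciphertexts of its choice. They prove it for superpolynomial masks and leave polynomial masks open.

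\subsection{Our contributions}

We answer the question positively for the two standard schemes for exact arithmetic, BGV \cite{BGV12} and BFV \cite{Bra12,FV12}, with Gaussian secrets.

Our method is a simulator for noisy polynomial queries (Section~\ref{sec:sim}). It receives one Gaussian-noised copy of a secret vector $x$, adds independent \emph{imaginary} noise, and answers queries by rejection sampling with a cosine weight. Its answers are within $O(e^{-\lambda})$ in total variation of the true answers $F(x)+\mathcal N(0,\sigma^2)$, provided $\sigma$ exceeds the combined size of the queries by a factor $2\sqrt\lambda$ (Theorem~\ref{thm:sampler}). The queries may be adaptive and of any degree, and whoever asks them may know $x$.

The cryptographic results rest on the fact that BGV and BFV decryption noise is a polynomial in the secrets with \emph{publicly computable} coefficients. If $B$ bounds this noise, then $Q$ masked noise values can be simulated without any knowledge of the messages once $\sigma\ge2B\sqrt{\lambda nQ}$ (Theorem~\ref{thm:leak}). Simulation security of threshold decryption follows (Theorem~\ref{thm:threshold}, Corollary~\ref{cor:bfv}). For BGV of any polynomial depth $L$, the smudging and the decryption modulus are polynomial. The largest modulus is $\lambda^{O(L)}$, as in the single-user scheme. We also extend the hardness of LWE with hints from linear to polynomial hints (Corollary~\ref{cor:hints}).

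For parameter selection, the smudging now grows like $\sqrt{\log(1/\delta)}$ rather than a power of $1/\delta$, where $\delta$ is the statistical error. Section~\ref{sec:numbers} gives figures, along with the cost of our analysis.

\subsection{Existing literature}

Several approaches reduce or avoid flooding. Bit-security arguments halve its exponent \cite{LMSS22}. Boudgoust and Scholl \cite{BS23} used R\'enyi divergence to argue game-based security with polynomial smudging, but Passel\`egue and Stehl\'e \cite{PS24} gave an attack on their homomorphic construction. Other work changes the protocol. Ciphertexts can be randomized by an uncorrupted server \cite{PS24,SW25}, and Okada and Takagi \cite{OT26} give a construction with short shares that needs no such server. There are also dedicated multiparty decryption protocols \cite{ZZLP25,Ajax} and a method using an auxiliary encryption scheme \cite{BSBC26}. Short shares are therefore not new in themselves. To our knowledge, ours is the first proof of simulation security with polynomial smudging for the plain one-round protocol on BGV or BFV ciphertexts that have been multiplied.

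The closest results concern LWE with noisy \emph{linear} hints. Reductions from LWE are known for non-adaptive hints \cite{KLSS23}, semi-adaptive hints \cite{DKL23,LSW25} and, most recently, fully adaptive hints \cite{HKM26}. Ogilvie \cite{Ogi25} applies such hints to approximate homomorphic encryption. Our Lemmas~\ref{lem:copy} and~\ref{lem:split} are instances of the Gaussian decomposition and convolution arguments of \cite{Pei10,BD20,KLSS23}. The new step is the passage from one linear hint to arbitrary polynomial hints.

That step has two antecedents in statistics. Adding imaginary noise to obtain unbiased estimates of an analytic function of a normal mean is a known device; see Stefanski and Cook \cite{SC95}. Lou, Bresler and Pananjady \cite{LBP25} use a signed kernel and rejection sampling to turn one scalar observation from $\mathcal N(\theta,1)$ into one from approximately $\mathcal N(f(\theta),\sigma^2)$. Their $\sigma$ is polylogarithmic in the inverse error, and their running time guarantee is polynomial in the inverse error. We need a multivariate, interactive simulator whose running time is polynomial in the \emph{logarithm} of the inverse error.

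\subsection{Threshold BGV framework}\label{sec:scheme}

Let $R=\Z[X]/(X^n+1)$ with $n$ a power of two, and let $R_q=R/qR$. We identify ring elements with coefficient vectors, and allow real or complex coefficients. The norm $\|\cdot\|$ is the largest absolute value of a coordinate, so $\|uv\|\le n\|u\|\|v\|$. We write $\round{\cdot}$ for rounding and $\phi_r$ for the density of $\mathcal N(0,r^2)$. The discrete Gaussian $\chi_r$ on $\Z$, or on a specified coset of $\Z$, has masses proportional to $\phi_r$. It is applied to ring elements coefficient by coefficient.

Fix a plaintext modulus $p\ge2$, a depth $L\ge1$, a fan-in $\omega$, a width $w$, and moduli $q_0>\dots>q_L$, all congruent to $1$ modulo $p$. Put $J=\lceil\log_2q_0\rceil$. All secrets and errors below are drawn from $\chi_{2w}$, and all elements named $a$ are uniform.

\paragraph{Keys.} Draw $s_0,\dots,s_L$. The public key is $(b,a)$ with $b=-as_0+pe \bmod q_0$. For $1\le\ell\le L$, $k\in\{1,2\}$ and $0\le j<J$, the evaluation key contains $a_{\ell kj}$ and
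\[
b_{\ell kj}=-a_{\ell kj}s_\ell+pe_{\ell kj}+2^js_{\ell-1}^k \bmod q_{\ell-1}.
\]

\paragraph{Encryption.} To encrypt $m\in R_p$, draw $u,e_1$ from $R$ and $e_0$ from the coset $m/p+R$. Output $c=(bu+pe_0,\ au+pe_1)\bmod q_0$. Encoding the message in the coset of the error follows \cite{LPR13}.

\paragraph{Evaluation.} A level-$\ell$ ciphertext is a sum modulo $q_\ell$ of at most $\omega$ basic level-$\ell$ ciphertexts. The basic level-$0$ ciphertexts are encryptions. A basic level-$\ell$ ciphertext is the product of two level-$(\ell-1)$ ciphertexts $c,c'$, computed as follows. Set $(\hat c_0,\hat c_1,\hat c_2)=(c_0c_0',\ c_0c_1'+c_1c_0',\ c_1c_1')$. Write $\hat c_k\equiv\sum_j2^j\hat c_{kj}\pmod{q_{\ell-1}}$ for $k=1,2$, where $\hat c_{kj}$ has binary coefficients. Switch keys:
\begin{equation}\label{eq:ks}
c^*=\Big(\hat c_0+\sum_{k,j}\hat c_{kj}b_{\ell kj},\ \sum_{k,j}\hat c_{kj}a_{\ell kj}\Big)\bmod q_{\ell-1}.
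\end{equation}
Then switch moduli. For $k=0,1$, let $c_k''=(q_\ell/q_{\ell-1})c_k^*+r_k$ be a nearest element of $c_k^*+pR$, so that $\|r_k\|\le p/2$. Output $c''\bmod q_\ell$. Multiplying by encryptions of $1$ raises the level of a ciphertext, so every arithmetic circuit of multiplicative depth $L$ can be evaluated for a suitable $\omega$.

\paragraph{Threshold decryption.} The access structure is a monotone formula with binary gates and $M$ leaves, each owned by a party. A dealer shares $s_L$ over $R_{q_L}$ as in \cite{BL88}. The root holds $s_L$, an OR gate copies its value to both children, and an AND gate splits its value into two uniformly random summands. Let $s^{(j)}$ be the value at leaf $j$. This covers additive sharing and, with polynomial $M$, every threshold structure \cite{Val84}. The decryption share of a level-$L$ ciphertext $c$ at leaf $j$ is
\[
D_j=c_1s^{(j)}+p\round{\sigma g_j}\bmod q_L,\qquad g_j\sim\mathcal N(0,I_n).
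\]
A qualified set of parties owns a set $I$ of leaves with $\sum_{j\in I}s^{(j)}=s_L$. It outputs the centered representative of $c_0+\sum_{j\in I}D_j$ modulo $q_L$, reduced modulo $p$.

\begin{assumption}[Ring-LWE]\label{as:lwe}
For each modulus $q$ of the scheme, $2J$ samples $(a_k,a_ks+e_k)\in R_q^2$, with $s$ and the $e_k$ drawn from $\chi_w$, are computationally indistinguishable from uniform.
\end{assumption}

We write $\eps$ for the best advantage against this assumption within the running time of our reductions, which is polynomial in that of the adversary.

\section{Noise flooding}\label{sec:flood}

This section describes what decryption leaks, defines security, and explains why the known arguments stop short.

Let $x$ collect the coefficients of all honestly drawn secrets, errors and encryption randomness. With $K$ honest encryptions its dimension is $d=n(L+2+2JL+3K)$. To each ciphertext $c$ we attach a \emph{noise polynomial} $E_c$, which is a vector of $n$ real polynomials in $x$. For an encryption, $E_c=eu+e_0+e_1s_0$. For a sum of ciphertexts, the polynomials add. For a product,
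\begin{equation}\label{eq:noise}
E_{c''}=\frac{q_\ell}{q_{\ell-1}}\Big(pE_cE_{c'}+\sum_{k,j}\hat c_{kj}e_{\ell kj}\Big)+\frac{r_0+r_1s_\ell}{p}.
\end{equation}
Here $\hat c_{kj}$, $r_0$ and $r_1$ are treated as constants, since anyone can compute them from the ciphertexts and public keys. Lemma~\ref{lem:noise} confirms that $c_0+c_1s_\ell\equiv pE_c(x)$ at level $\ell$.

We use two security games. In both, the adversary receives the public and evaluation keys and then makes the following moves adaptively.
\begin{enumerate}
\item[(i)] It obtains up to $K$ honest encryptions of messages of its choice.
\item[(ii)] It makes its own encryptions, declaring the message and any valid randomness $(u,e_0,e_1)$ of norm at most a parameter $\beta$. This randomness enters $E_c$ as a constant.
\item[(iii)] Up to $Q$ times, it specifies an evaluation of existing ciphertexts that yields a level-$L$ ciphertext $c$.
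\end{enumerate}
In the \emph{leakage game}, move (iii) returns $E_c(x)+\sigma g$ with a fresh $g\sim\mathcal N(0,I_n)$. In the \emph{threshold game}, it returns all shares $D_1,\dots,D_M$. In that game the adversary also chooses an unqualified set of parties before its first move (iii), and receives their key shares.

A simulator must produce everything the adversary receives. It sees the moves, but not the messages in (i). In the threshold game it is also told the plaintext value of each evaluation in (iii). In the leakage game it is told nothing more, so a simulator for that game implies semantic security in the presence of masked noise, the property considered in \cite{Tulva}.

Flooding replaces $E+\sigma g$ by $\sigma g$. For large $\sigma$ their total variation distance is about $\|E\|_2/(\sigma\sqrt{2\pi})$, so this argument needs superpolynomial $\sigma$. No generic argument can do better. Indeed, adding the message bit to the decryption noise of a scheme with centered, polynomially bounded noise preserves semantic security. It also shifts the mean of the leakage by $1$, which is detectable when $\sigma$ is polynomial. The structure of the noise must therefore be used.

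A bound on $Q$ is also unavoidable. Averaging about $p^2\sigma^2\log n$ leakages of one ciphertext recovers $pE_c(x)\in R$ exactly, and hence $s_L$ when $c_1$ is invertible. So $\sigma$ must grow like $\sqrt Q$.

Linear hints can be simulated from a noisy copy $h=x+\tau Z$, where $Z$ is standard normal. One evaluates the hint at $h$ and adds whatever variance is missing. This already fails for $F(x)=x^2$, since the variance $4\tau^2x^2+2\tau^4$ of $F(h)$ depends on the unknown $x$. The polynomial $E_c$ can have degree $2^{L+1}$.

\section{Complex shift simulator}\label{sec:sim}

\subsection{Simulating polynomial queries}

We first treat a problem that involves no cryptography. An \emph{analyst} makes two kinds of moves, in any order and adaptively. It may \emph{deposit} a real number $x_k$. It may also, up to $T$ times, \emph{query} a real polynomial $F_t$ in the variables deposited so far. In the real interaction it receives $y_t=F_t(x)+\sigma g_t$, with independent standard normal $g_t$.

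The sampler below sees the queries, but in place of each deposit it sees only $h_k=x_k+\tau Z_k$. The $Z_k$ are independent standard normals hidden from the analyst.

\begin{proc}[Complex shift]\label{st:1}
On receiving $h_k$, draw a standard normal $Z_k'$ and store $W_k=h_k+\ii\tau Z_k'$. Start with the angle $\Theta_0=0$.
\end{proc}

\begin{proc}[Cosine-weighted answer]\label{st:2}
On query $F_t$, write $F_t(W)=\mu_t+\ii\sigma\nu_t$ with $\mu_t,\nu_t$ real. Draw $g\sim\mathcal N(0,1)$ and accept it with probability $\max\{\cos(\Theta_{t-1}+\nu_tg),0\}$. Repeat until acceptance, aborting the interaction after $N_0=2\lambda+\lceil\log_2T\rceil$ failures. Answer $y_t=\mu_t+\sigma g$ and set $\Theta_t=\Theta_{t-1}+\nu_tg$.
\end{proc}

The idea is to estimate the likelihood of the whole transcript without bias. The law of $W-x$ is invariant under complex rotations. By the mean value property, $\prod_t\phi_\sigma(y_t-F_t(W))$ therefore averages to the true density $\prod_t\phi_\sigma(y_t-F_t(x))$, once rare large values are truncated. This estimate is complex valued, but its real part is
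\[
\prod_t\phi_\sigma(y_t-\mu_t)\cdot\exp\Big(\tfrac12\sum_t\nu_t^2\Big)\cos\Theta_T .
\]
When $\sum_t\nu_t^2$ is of order $1/\lambda$, the angle stays near zero except with probability $e^{-\Omega(\lambda)}$. The real part is then almost a probability density, and Step~\ref{st:2} samples from it one answer at a time.

\subsection{Simulating decryption}

\begin{proc}[Noise leakage]\label{st:3}
Output uniformly random public keys, evaluation keys and honest ciphertexts. For each coordinate of $x$, draw $h_k\sim\mathcal N(0,8w^2)$. Answer a leakage query by running Steps~\ref{st:1} and~\ref{st:2}, with $\tau=2w$, on the $n$ coordinates of $E_c$.
\end{proc}

To simulate shares, label the formula as follows. The root, which the corrupted set does not satisfy, gets label $1$. An OR gate with label $1$ passes it to both children. An AND gate with label $1$ passes it to one unsatisfied child. All other nodes get label $0$. Let $\kappa_j$ be the label of leaf $j$. Only unsatisfied nodes get label $1$, so $\kappa_j=0$ at every corrupted leaf.

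\begin{proc}[Decryption shares]\label{st:4}
Draw a sharing $(o^{(j)})_j$ of zero and use it for the corrupted key shares. To decrypt $c$ with plaintext $m$, output $D_j=c_1o^{(j)}+p\round{\sigma g_j}$ if $\kappa_j=0$. If $\kappa_j=1$, obtain a fresh leakage $y$ of $c$ from Step~\ref{st:3} and output
\[
D_j=c_1o^{(j)}+m-c_0+p\round{y-m/p}\bmod q_L.
\]
\end{proc}

Complex numbers occur only in the simulation. The parties run the protocol of Section~\ref{sec:scheme}.

\section{Theoretical investigations}\label{sec:theory}

We analyze the sampler, then establish the two properties of BGV that we need, and finally combine them. All proofs are in the Supplementary Material.

\subsection{Notation and assumptions}

The security parameter $\lambda\ge10$ is an integer. Define
\[
\beta=6w\sqrt\lambda,\qquad B_0=3\omega n\beta^2,\qquad B_1=\dots=B_L=B=2\omega n\beta .
\]

\begin{assumption}[Parameters]\label{as:par}
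We have $w\ge\sqrt\lambda/\pi$, and $q_{\ell-1}/q_\ell\ge pB_{\ell-1}^2/\beta+2J$ for $1\le\ell\le L$.
\end{assumption}

The first condition is a smoothing requirement. The second is the usual requirement that modulus switching undo the noise growth of one multiplication.

As is customary, we count real arithmetic and Gaussian sampling as elementary operations. When $\|W\|\le\beta$, which fails with probability $O(de^{-\lambda})$, all intermediate noise values are bounded by $2^{\mathrm{poly}(\lambda)}$. Polynomially many bits of precision therefore suffice to produce the rounded answers.

\subsection{Properties of the sampler}

\begin{thm}[Smudging for polynomial queries]\label{thm:sampler}
Let $\sigma,\tau>0$, and consider any analyst, even a computationally unbounded one. Let $\xi$ be independent of the real interaction, with independent coordinates distributed as $\tau(Z+\ii Z')$ for independent standard normals $Z,Z'$. For the deposits and queries of the real interaction, put
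\[
\Gamma=\max_{\zeta\in\mathbb C,\ |\zeta|=1}\ \sum_{t\le T}\big(\operatorname{Im}F_t(x+\zeta\xi)\big)^2 .
\]
Then the analyst's views in the real interaction and in the interaction with Steps~\ref{st:1} and~\ref{st:2} are at total variation distance at most
\[
\Prob\big[\Gamma>\sigma^2/(4\lambda)\big]+8e^{-\lambda}.
\]
\end{thm}

Neither the degree nor the dimension appears in this bound. We will control $\Gamma$ by a worst-case estimate, but any bound that holds with high probability can be used instead.

\subsection{Properties of the BGV noise}

\begin{lem}[Polynomial noise]\label{lem:noise}
Suppose Assumption~\ref{as:par} holds. In either game, a level-$\ell$ ciphertext $c$ with plaintext $m$ satisfies
\[
c_0+c_1s_\ell\equiv pE_c(x)\pmod{q_\ell R},\qquad pE_c(x)\in m+pR .
\]
Moreover, whatever the values of the public keys and ciphertexts, $\|E_c(z)\|\le B_\ell$ for all $z\in\mathbb C^d$ with $\|z\|\le\beta$. The value $E_c(z)$ can be computed from $z$ and public data in polynomial time.
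\end{lem}

This is the textbook noise analysis. It uses only the triangle inequality and submultiplicativity of the norm, so it remains valid at complex points.

\begin{lem}[Security given a noisy copy]\label{lem:copy}
Suppose Assumptions~\ref{as:lwe} and~\ref{as:par} hold. Give an adversary the public and evaluation keys and $K$ honest encryptions of adaptively chosen messages. Also give it $h_k=x_k+2wZ_k$ for each coordinate of $x$, when that coordinate is drawn. Its advantage in distinguishing this from uniform keys and ciphertexts together with independent $h_k\sim\mathcal N(0,8w^2)$ is at most $(L+1+K)\eps+12de^{-\lambda}$.
\end{lem}

The reason is that, given $h$, the vector $x$ is still a discrete Gaussian wide enough to contain a Ring-LWE secret and error.

\subsection{Security of the protocol}

\begin{thm}[Polynomial masking]\label{thm:leak}
Suppose Assumptions~\ref{as:lwe} and~\ref{as:par} hold and $\sigma\ge2B\sqrt{\lambda nQ}$. The advantage of an adversary in distinguishing the leakage game from its simulation by Step~\ref{st:3} is at most
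\begin{equation}\label{eq:adv}
(L+1+K)\,\eps+(16d+8)e^{-\lambda}.
\end{equation}
\end{thm}

\begin{thm}[Threshold decryption]\label{thm:threshold}
Suppose Assumptions~\ref{as:lwe} and~\ref{as:par} hold, and
\begin{equation}\label{eq:par}
\sigma\ge2B\sqrt{\lambda nMQ},\qquad q_L>2p\Big(B+M\big(\sigma\sqrt{2\lambda}+\tfrac12\big)\Big).
\end{equation}
Then all $Q$ decryptions are correct except with probability $(3d+2nMQ)e^{-\lambda}$. The advantage of an adversary in distinguishing the threshold game from its simulation by Steps~\ref{st:3} and~\ref{st:4} is at most \eqref{eq:adv}. For additive sharing, $M$ may be replaced by $1$ in the condition on $\sigma$.
\end{thm}

If $n,w,p,\omega,L,M,Q$ are polynomial in $\lambda$, then $\sigma$, $q_L$ and all ratios $q_{\ell-1}/q_\ell$ can be taken polynomial. Each share then has $O(n\log\lambda)$ bits, and $q_0=\lambda^{O(L)}$. At constant depth every modulus is polynomial. The parameters do not depend on $K$.

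\section{Extensions}

\subsection{The BFV scheme}

BFV uses a single modulus $q$. Put $\Delta=q/p$ and $J=\lceil\log_2q\rceil$. The keys are as in Section~\ref{sec:scheme}, without the factor $p$ on the errors. An encryption is $(bu+\Delta m+e_0,\ au+e_1)$, with $e_0$ drawn from the coset $-\Delta m+R$. When $p$ divides $q$, this coset is $R$ and the encryption is the usual one.

To multiply, form $(\hat c_0,\hat c_1,\hat c_2)$ over $R$ from centered representatives, replace each $\hat c_k$ by $\round{(p/q)\hat c_k}$, and apply \eqref{eq:ks}. The shares are $D_j=c_1s^{(j)}+\round{\sigma g_j}$, and the plaintext is $\round{(p/q)(c_0+\sum_{j\in I}D_j)}\bmod p$. The noise polynomial, given in the proof, now satisfies $c_0+c_1s_\ell-E_c(x)\in\Delta m+qR$.

\begin{coro}[BFV]\label{cor:bfv}
Theorems~\ref{thm:leak} and~\ref{thm:threshold} hold for BFV with $q_L=q$ and $B=3\omega Jn\beta^2(4\omega pn^2\beta)^L$. Assumption~\ref{as:par} is replaced by $w\ge\sqrt\lambda/\pi$ and $q\ge B$.
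\end{coro}

When $p$ divides $q$, the value $E_c(x)$ is the ordinary integer decryption noise. Rounding the leakage then gives this noise plus an independent integer mask.

\subsection{LWE with polynomial hints}

Let $A$ be a matrix over $\Z_q$ from any distribution. This includes the ring and module cases. In this subsection $\eps$ is the advantage in distinguishing $(A,As+e)$ from $A$ and a uniform vector, for $s,e$ drawn from $\chi_w$.

\begin{coro}[Adaptive polynomial hints]\label{cor:hints}
Let $w\ge\sqrt\lambda/\pi$, and draw $x=(s,e)\in\Z^d$ from $\chi_{2w}$. An adversary receives $A$ and either $As+e$ or a uniform vector. It then adaptively submits efficiently evaluable real polynomials $F_t$, and receives $F_t(x)+\sigma g_t$. Suppose that on every transcript
\[
\sum_t\ \sup_{z\in\mathbb C^d,\ \|z\|\le\beta}|F_t(z)|^2\le\frac{\sigma^2}{4\lambda}.
\]
Then its distinguishing advantage is at most $\eps+(32d+16)e^{-\lambda}$.
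\end{coro}

For linear hints we do not claim better parameters than the dedicated reductions \cite{KLSS23,LSW25,HKM26}.

\section{Parameter illustration}\label{sec:numbers}

Take additive sharing with $n=2^{15}$, $Q=2^{10}$ and $d\le2^{35}$. For statistical error $\delta$, the total variation flooding bound asks for $\sigma/B=\sqrt{nQ/(2\pi)}/\delta$. For Theorem~\ref{thm:threshold} it suffices to take $\lambda=\lceil\ln(2^{40}/\delta)\rceil$ and $\sigma/B=2\sqrt{\lambda nQ}$. The table evaluates these two formulas.

\begin{center}
\begin{tabular}{cccc}
\hline\hline
$\delta$ & $\lambda$ & $\log_2(\sigma/B)$, flooding & $\log_2(\sigma/B)$, Theorem~\ref{thm:threshold}\\
\hline
$2^{-40}$ & 56 & 51.2 & 16.4\\
$2^{-80}$ & 84 & 91.2 & 16.7\\
$2^{-128}$ & 117 & 139.2 & 16.9\\
\hline\hline
\end{tabular}
\end{center}

Our analysis has a cost that the table does not show. The radius $\beta$ is four times the corresponding tail bound for errors of width $w$. One factor of two comes from the wider secrets, and the other from the complex shift. For BGV this adds about two bits to $q_L$ and about $2L+6$ bits to $q_0$. The shares thus shrink at every depth, while the saving in $q_0$ is largest for shallow circuits.

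\section{Closing remarks}

One noisy copy of the secrets is enough to simulate the smudged decryption noise of BGV and BFV. As a result, their standard threshold decryption is secure with polynomial smudging.

Our theorems assume Gaussian secrets, a leveled key chain, a trusted dealer and a single corruption phase. They count a plaintext as revealed once its shares are requested, so they do not cover the stronger model of \cite{Tulva}, which allows some shares of challenge ciphertexts. They also do not cover TFHE or CKKS, for which we have no analogue of Lemma~\ref{lem:noise}. Theorem~\ref{thm:sampler} holds for any distribution of the secrets. For ternary secrets, the missing ingredient is therefore only Lemma~\ref{lem:copy}.

\appendix
\section{Supplementary Material: proofs}

\subsection{Proof of Theorem~\ref{thm:sampler}}

Condition on the analyst's coins, and pad with zero queries so that there are exactly $T$. A transcript $y\in\mathbb R^T$ then determines all deposits and queries. The query $F_t$ and the deposits it involves depend only on $y_1,\dots,y_{t-1}$. In the simulation $W=x+\xi$, where $\xi=\tau(Z+\ii Z')$ can be drawn in advance.

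For any pair $(y,\xi)$, define real numbers by
\[
F_t(x+\xi)=\mu_t+\ii\sigma\nu_t,\qquad g_t=\frac{y_t-\mu_t}{\sigma},\qquad
\Theta_t=\sum_{k\le t}\nu_kg_k,\qquad V_t=\sum_{k\le t}\nu_k^2 .
\]
Put $v=1/(4\lambda)$ and $\rho_\xi(y)=\prod_t\phi_\sigma(y_t-\mu_t)$. Extending $\phi_\sigma$ to an entire function, set
\begin{equation}\label{eq:lik}
\Lambda(y,\xi)=\prod_t\phi_\sigma\big(y_t-F_t(x+\xi)\big)=\rho_\xi(y)\exp\big(V_T/2+\ii\Theta_T\big).
\end{equation}
The second equality follows by expanding the squares. The real transcript has density $\Lambda(y,0)$. Let $f_\xi(y)$ be the subprobability density of completed simulated transcripts given $\xi$.

\paragraph{The angle rarely becomes large.}
Let $\mathcal B$ be the set of $(y,\xi)$ with $V_T\le v$ and $\max_t|\Theta_t|>\pi/4$. For fixed $\xi$, the function $\rho_\xi$ is a probability density. Under it the $g_t$ are independent standard normals, and $\nu_t$ depends only on the past. Hence $\exp(\pm\gamma\Theta_t-\gamma^2V_t/2)$ are martingales of mean one. The maximal inequality with $\gamma=\pi/(4v)$ gives
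\begin{equation}\label{eq:exit}
\int\rho_\xi(y)\mathbf 1_{\mathcal B}(y,\xi)\,dy\le2e^{-\pi^2/(32v)}=2e^{-\pi^2\lambda/8}\le2e^{-\lambda}.
\end{equation}

\paragraph{A lower bound on the simulated density.}
We claim that whenever $V_T\le v$,
\begin{equation}\label{eq:lower}
f_\xi(y)\ge(1-5e^{-\lambda})\operatorname{Re}\Lambda(y,\xi)-e^{v/2}\rho_\xi(y)\mathbf 1_{\mathcal B}(y,\xi).
\end{equation}
On $\mathcal B$ the right side is nonpositive by \eqref{eq:lik}. So assume $|\Theta_t|\le\pi/4$ for all $t$. Let $\alpha_t=\E_g\max\{\cos(\Theta_{t-1}+\nu_tg),0\}$ be the acceptance probability of one trial. Then
\[
f_\xi(y)=\rho_\xi(y)\prod_t\frac{\cos\Theta_t}{\alpha_t}\big(1-(1-\alpha_t)^{N_0}\big).
\]
Without the positive part, the expectation would be
\[
\bar\alpha_t=\E_g\cos(\Theta_{t-1}+\nu_tg)=e^{-\nu_t^2/2}\cos\Theta_{t-1}\ge\tfrac12 .
\]
The cosine can be negative only if $|\nu_tg|>\pi/4$. Put $\delta_t=\exp(-\pi^2/(32\nu_t^2))$, with $\delta_t=0$ if $\nu_t=0$. The Gaussian tail bound gives
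\[
\tfrac12\le\bar\alpha_t\le\alpha_t\le\bar\alpha_t+2\delta_t\le\bar\alpha_t(1+4\delta_t).
\]
The function $r\mapsto r^{-1}e^{-\pi^2/(32r)}$ increases on $(0,\pi^2/32]$, an interval that contains $v$. Therefore
\[
\sum_t\delta_t\le\sum_t\frac{\nu_t^2}{v}\,e^{-\pi^2/(32v)}\le e^{-\lambda}.
\]
Also $\sum_t(1-\alpha_t)^{N_0}\le T2^{-N_0}\le e^{-\lambda}$. Finally, the product $\prod_t(\cos\Theta_t)/\bar\alpha_t$ telescopes to $e^{V_T/2}\cos\Theta_T$. Together these give
\[
f_\xi(y)\ge(1-4e^{-\lambda})(1-e^{-\lambda})\,\rho_\xi(y)e^{V_T/2}\cos\Theta_T,
\]
which implies \eqref{eq:lower}.

\paragraph{Averaging over the shift.}
Fix $y$, which fixes $x$ and all the $F_t$. Define
\[
\Omega_y=\Big\{\xi:\ \max_{|\zeta|=1}\sum_t\big(\operatorname{Im}F_t(x+\zeta\xi)\big)^2\le\sigma^2v\Big\}.
\]
On $\Omega_y$ we have $V_T\le v$, so $\Lambda(y,\cdot)$ is bounded there. Both $\Omega_y$ and the law of $\xi$ are invariant under $\xi\mapsto e^{\ii\theta}\xi$. Since $\zeta\mapsto\Lambda(y,\zeta\xi)$ is entire, the mean value property gives
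\[
\E\big[\mathbf 1_{\Omega_y}(\xi)\Lambda(y,\xi)\big]
=\E\Big[\mathbf 1_{\Omega_y}(\xi)\,\frac1{2\pi}\int_0^{2\pi}\Lambda(y,e^{\ii\theta}\xi)\,d\theta\Big]
=\Prob[\xi\in\Omega_y]\,\Lambda(y,0).
\]
The simulated density is $f(y)=\E f_\xi(y)\ge\E[\mathbf 1_{\Omega_y}(\xi)f_\xi(y)]$. By \eqref{eq:lower},
\[
\Lambda(y,0)-f(y)\le\Lambda(y,0)\big(\Prob[\xi\notin\Omega_y]+5e^{-\lambda}\big)+e^{v/2}\,\E\big[\rho_\xi(y)\mathbf 1_{\mathcal B}(y,\xi)\big].
\]
The real interaction never aborts, so the total variation distance is $\int(\Lambda(y,0)-f(y))_+\,dy$. By Fubini's theorem and \eqref{eq:exit}, it is at most
\[
\Prob[\Gamma>\sigma^2v]+5e^{-\lambda}+2e^{v/2}e^{-\lambda}\le\Prob[\Gamma>\sigma^2v]+8e^{-\lambda}.
\]
Averaging over the analyst's coins completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:noise}}

For an encryption, $c_0+c_1s_0\equiv p(eu+e_0+e_1s_0)$ and $pe_0\in m+pR$. Both relations are preserved by sums.

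For a product of ciphertexts with plaintexts $m,m'$, put $E^*=pE_cE_{c'}+\sum_{k,j}\hat c_{kj}e_{\ell kj}$, evaluated at $x$. By induction, $pE^*\in mm'+pR$ and
\[
\hat c_0+\hat c_1s_{\ell-1}+\hat c_2s_{\ell-1}^2\equiv p^2E_c(x)E_{c'}(x)\pmod{q_{\ell-1}R}.
\]
So \eqref{eq:ks} gives $c_0^*+c_1^*s_\ell=pE^*+q_{\ell-1}\eta$ for some $\eta\in R$. By the definition of $c''$ and \eqref{eq:noise},
\[
c_0''+c_1''s_\ell=pE_{c''}(x)+q_\ell\eta .
\]
In particular $pE_{c''}(x)\in R$. Since $c''\equiv c^*$ and $q_\ell\equiv q_{\ell-1}$ modulo $p$, comparing the two equalities gives $pE_{c''}(x)\equiv pE^*\equiv mm'\pmod{pR}$.

Now let $z$ be complex with $\|z\|\le\beta$. An encryption has $\|E_c(z)\|\le2n\beta^2+\beta\le B_0/\omega$. For a product, induction and Assumption~\ref{as:par} give
\[
\|E_{c''}(z)\|\le\frac{q_\ell}{q_{\ell-1}}\big(pnB_{\ell-1}^2+2Jn\beta\big)+\frac{1+n\beta}{2}\le2n\beta=B_\ell/\omega .
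\]
Summing at most $\omega$ basic ciphertexts gives the bound. The recursion \eqref{eq:noise} computes $E_c(z)$ gate by gate. \qed

\subsection{Proof of Lemma~\ref{lem:copy}}

We begin with a one-dimensional fact.

\begin{lem}[Splitting]\label{lem:split}
Let $w\ge\sqrt\lambda/\pi$, and let $\mathcal C$ be a coset of $\Z$ in $\mathbb R$. Draw $x$ from $\chi_{2w}$ on $\mathcal C$, and put $h=x+2wZ$. Then $\Prob[|x|>\beta/2]\le3e^{-\lambda}$. Moreover, $(x,h)$ is within total variation distance $12e^{-\lambda}$ of $(x'+x'',h')$, generated as follows. Draw $h'\sim\mathcal N(0,8w^2)$, draw $x''\in\mathcal C$ with masses proportional to $\phi_w(x''-h'/2)$, and independently draw $x'$ from $\chi_w$ on $\Z$.
\end{lem}

\begin{proof}
For $r\ge w/\sqrt2$ and real $\mu$, Poisson summation gives
\begin{equation}\label{eq:poisson}
\Big|\sum_{k\in\Z}\phi_r(k-\mu)-1\Big|\le2\sum_{k\ge1}e^{-2\pi^2r^2k^2}\le\epsilon:=3e^{-\lambda}.
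\end{equation}
Completing the square yields $\E e^{\gamma x}\le e^{2w^2\gamma^2}(1+\epsilon)/(1-\epsilon)$. Chernoff's bound at $\beta/2=3w\sqrt\lambda$ proves the tail estimate.

Next use the identities
\[
\phi_{2w}(x)\phi_{2w}(h-x)=\phi_{\sqrt8w}(h)\phi_{\sqrt2w}(x-h/2),\qquad
\phi_w(k)\phi_w(\mu-k)=\phi_{\sqrt2w}(\mu)\phi_{w/\sqrt2}(k-\mu/2).
\]
Take $\mu=x-h/2$ in the second and sum over $k\in\Z$. This shows that the ratio of the two joint densities on $\mathcal C\times\mathbb R$ has the form $S_1S_2/(S_3S_4)$, where each $S_k$ is a sum as in \eqref{eq:poisson}. The ratio is at least $(1-\epsilon)^2/(1+\epsilon)^2\ge1-4\epsilon$, which proves the claim.
\end{proof}

Apply Lemma~\ref{lem:split} to each coordinate at the moment it is drawn, conditionally on the past. At a total cost of $12de^{-\lambda}$, we may assume that $x=x'+x''$ and that the $h_k$ are independent $\mathcal N(0,8w^2)$ variables. The coordinates of $x'$ are fresh samples of $\chi_w$. The coordinates of $x''$ are sampled from $h$ and the cosets alone, so a reduction can generate them.

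For $\ell=L,L-1,\dots,1$ in turn, replace the level-$\ell$ evaluation key by a uniform one. To justify this, write
\[
b_{\ell kj}=\big(-a_{\ell kj}s_\ell'+pe_{\ell kj}'\big)+\big(-a_{\ell kj}s_\ell''+pe_{\ell kj}''+2^js_{\ell-1}^k\big).
\]
The level-$(\ell+1)$ key, if there is one, is already uniform. So $s_\ell'$ and the $e_{\ell kj}'$ occur only in the first bracket. Given a Ring-LWE challenge $(\tilde a,\tilde b)$, set $a_{\ell kj}=-p\tilde a$ and use $p\tilde b$ for that bracket. Since $p$ is invertible modulo $q_{\ell-1}$, this produces the real key or a uniform key, according to the challenge. The same argument then makes the public key uniform.

With $(b,a)$ uniform, an honest ciphertext equals
\[
(bu'+pe_0',\ au'+pe_1')+(bu''+pe_0'',\ au''+pe_1''),
\]
where $pe_0''\in R$. Together with $(b,a)$, the first pair is $p$ times two Ring-LWE samples with secret $u'$. We can therefore replace the $K$ ciphertexts by uniform ones, one at a time. In total, Assumption~\ref{as:lwe} is used $L+1+K$ times. \qed

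\subsection{Proof of Theorem~\ref{thm:leak}}

View the adversary and the challenger together as one analyst. It deposits each coordinate of $x$ when that coordinate is drawn. For each leakage request it queries the $n$ coordinates of $E_c$, so $T=nQ$. The real interaction of this analyst is the leakage game.

Take $\tau=2w$. Then $\Prob[|\xi_k|>\beta/2]=e^{-9\lambda/8}$. By Lemma~\ref{lem:split} and a union bound, except with probability $4de^{-\lambda}$ we have $\|x+\zeta\xi\|\le\beta$ for all $|\zeta|=1$. In that case Lemma~\ref{lem:noise} gives $\Gamma\le nQB^2\le\sigma^2/(4\lambda)$. By Theorem~\ref{thm:sampler}, answering the leakage requests with Steps~\ref{st:1} and~\ref{st:2} changes the adversary's view by at most $(4d+8)e^{-\lambda}$.

In this modified game the answers are computed efficiently from $h$ and public data. The adversary and the sampler together thus form an adversary for Lemma~\ref{lem:copy}. Passing to the uniform experiment of that lemma gives exactly Step~\ref{st:3}. Adding the two errors gives \eqref{eq:adv}. \qed

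\subsection{Proof of Theorem~\ref{thm:threshold}}

Except with probability $(3d+2nMQ)e^{-\lambda}$, we have $\|x\|\le\beta$ and all the vectors $g_j$ satisfy $\|g_j\|\le\sqrt{2\lambda}$. By Lemma~\ref{lem:noise},
\[
c_0+\sum_{j\in I}D_j\equiv pE_c(x)+p\sum_{j\in I}\round{\sigma g_j}\pmod{q_LR}.
\]
The right side lies in $m+pR$, and has norm below $q_L/2$ by \eqref{eq:par}. This proves correctness.

For security, call an assignment of values to the nodes of the formula valid if OR gates copy their value and the children of each AND gate sum to its value. A sharing of $s_L$ is uniform among the valid assignments with root value $s_L$. The labels of Section~\ref{sec:sim}, multiplied by $s_L$, form one such assignment. Hence $s^{(j)}=o^{(j)}+\kappa_js_L$ has the correct distribution when $(o^{(j)})_j$ is an independent sharing of zero.

If $\kappa_j=0$, then the key share and the decryption share at leaf $j$ are exactly as in Step~\ref{st:4}. This includes all corrupted leaves. If $\kappa_j=1$, use $c_1s_L\equiv pE_c(x)-c_0$ and $E_c(x)-m/p\in R$ to obtain
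\[
D_j\equiv c_1o^{(j)}+m-c_0+p\round{(E_c(x)+\sigma g_j)-m/p}\pmod{q_LR}.
\]
So Step~\ref{st:4}, run with true leakages, reproduces the threshold game exactly. It uses at most $MQ$ leakages. For additive sharing exactly one $\kappa_j$ equals $1$, and it uses at most $Q$. A reduction that runs the adversary knows all the messages, and hence each $m$. Theorem~\ref{thm:leak} now gives the result. \qed

\subsection{Proof of Corollary~\ref{cor:bfv}}

We first prove the analogue of Lemma~\ref{lem:noise}. For an encryption take $E_c=eu+e_0+e_1s_0$, and add polynomials for sums. For a product, write $s=s_{\ell-1}$. Define the polynomials $P=c_0+c_1s$ and $P'=c_0'+c_1's$ using centered representatives. Let $r_k=\round{(p/q)\hat c_k}-(p/q)\hat c_k$, and let $\hat c_{kj}$ be the binary digits of the rounded elements. Put
\[
E_{c''}=\frac pq\big(PE_{c'}+P'E_c-E_cE_{c'}\big)+r_0+r_1s+r_2s^2+\sum_{k,j}\hat c_{kj}e_{\ell kj}.
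\]
All coefficients are public. At the point $x$, induction gives $P-E_c\in\Delta(m+pR)$ and $P'-E_{c'}\in\Delta(m'+pR)$. Therefore $(p/q)(P-E_c)(P'-E_{c'})\in\Delta mm'+qR$. By \eqref{eq:ks},
\[
c_0''+c_1''s_\ell\equiv\frac pqPP'+r_0+r_1s+r_2s^2+\sum_{k,j}\hat c_{kj}e_{\ell kj}\pmod{qR}.
\]
Subtracting $E_{c''}(x)$ gives $c_0''+c_1''s_\ell-E_{c''}(x)\in\Delta mm'+qR$, as required.

Now put $B_\ell=3\omega Jn\beta^2(4\omega pn^2\beta)^\ell$, so that $B_\ell\le q$. At a complex point with $\|z\|\le\beta$, an encryption has noise at most $B_0/\omega$, and $\|P\|,\|P'\|\le qn\beta$. For a product,
\[
\|E_{c''}(z)\|\le2pn^2\beta B_{\ell-1}+pnB_{\ell-1}+\tfrac32n^2\beta^2+2Jn\beta\le4pn^2\beta B_{\ell-1}=B_\ell/\omega .
\]

The proof of Lemma~\ref{lem:copy} applies with the factors $p$ deleted, because $\Delta m+e_0''\in R$. The proof of Theorem~\ref{thm:leak} is unchanged. In Step~\ref{st:4}, the shares become $c_1o^{(j)}+\round{\sigma g_j}$ if $\kappa_j=0$, and $c_1o^{(j)}-c_0+\round{\Delta m+y}$ if $\kappa_j=1$. With true leakages these are exact, because $\Delta m+E_c(x)\in R$. Finally, \eqref{eq:par} keeps the total decryption error below $\Delta/2$, which gives correctness. \qed

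\subsection{Proof of Corollary~\ref{cor:hints}}

In each of the two experiments, answer the hints by Steps~\ref{st:1} and~\ref{st:2} with $\tau=2w$. As in the proof of Theorem~\ref{thm:leak}, this costs $(4d+8)e^{-\lambda}$. Then apply Lemma~\ref{lem:split}, at a cost of $12de^{-\lambda}$. The hints now depend on $x$ only through $h$, which is independent of $x'=(s',e')$.

Given an LWE challenge $(A,\tilde b)$, sample $h$ and $x''=(s'',e'')$, and run the adversary on $(A,\ \tilde b+As''+e'')$. This produces the first modified experiment if $\tilde b=As'+e'$, and the second if $\tilde b$ is uniform. \qed

\begin{thebibliography}{99}\small
\bibitem{AJL12} G. Asharov, A. Jain, A. L\'opez-Alt, E. Tromer, V. Vaikuntanathan and D. Wichs. Multiparty computation with low communication, computation and interaction via threshold FHE. EUROCRYPT 2012.
\bibitem{BL88} J. Benaloh and J. Leichter. Generalized secret sharing and monotone functions. CRYPTO 1988.
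\bibitem{BD10} R. Bendlin and I. Damg\aa rd. Threshold decryption and zero-knowledge proofs for lattice-based cryptosystems. TCC 2010.
\bibitem{BSBC26} A. Bondarchuk, R. Sirdey, A. Boudguiga and O. Chakraborty. Threshold (T)FHE without smudging by means of correct threshold additive HE. IACR ePrint 2026/901.
\bibitem{BGG18} D. Boneh, R. Gennaro, S. Goldfeder, A. Jain, S. Kim, P. Rasmussen and A. Sahai. Threshold cryptosystems from threshold fully homomorphic encryption. CRYPTO 2018.
\bibitem{BS23} K. Boudgoust and P. Scholl. Simple threshold (fully homomorphic) encryption from LWE with polynomial modulus. ASIACRYPT 2023.
\bibitem{Bra12} Z. Brakerski. Fully homomorphic encryption without modulus switching from classical GapSVP. CRYPTO 2012.
\bibitem{BD20} Z. Brakerski and N. D\"ottling. Hardness of LWE on general entropic distributions. EUROCRYPT 2020.
\bibitem{BGV12} Z. Brakerski, C. Gentry and V. Vaikuntanathan. (Leveled) fully homomorphic encryption without bootstrapping. ITCS 2012.
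\bibitem{CSBB24} M. Checri, R. Sirdey, A. Boudguiga and J.-P. Bultel. On the practical CPA$^D$ security of ``exact'' and threshold FHE schemes and libraries. IACR ePrint 2024/116.
\bibitem{CCPSS24} J. H. Cheon, H. Choe, A. Passel\`egue, D. Stehl\'e and E. Suvanto. Attacks against the IND-CPA$^D$ security of exact FHE schemes. IACR ePrint 2024/127.
\bibitem{Tulva} V. Cini, A. Guimar\~aes, R. W. F. Lai, M. Osadnik and I. K. Y. Woo. Tulva: Practical asynchronous threshold FHE. arXiv:2610.20521, 2026.
\bibitem{DKL23} N. D\"ottling, D. Kolonelos, R. W. F. Lai, C. Lin, G. Malavolta and A. Rahimi. Efficient laconic cryptography from learning with errors. EUROCRYPT 2023.
\bibitem{FV12} J. Fan and F. Vercauteren. Somewhat practical fully homomorphic encryption. IACR ePrint 2012/144.
\bibitem{Ajax} Z. Hu, H. Liang, X. Wang, X. Xie, K. Yang, Y. Yu and W. Zhang. Ajax: Fast threshold fully homomorphic encryption without noise flooding. USENIX Security 2026.
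\bibitem{HKM26} Y. Hwang, S. Katsumata, S. Min, G. Niot and Y. Song. Proving threshold Regev PKE from adaptive Hint-MLWE: Efficient, non-interactive, and CCA secure. IACR ePrint 2026/1585.
\bibitem{KLSS23} D. Kim, D. Lee, J. Seo and Y. Song. Toward practical lattice-based proof of knowledge from Hint-MLWE. CRYPTO 2023.
\bibitem{LSW25} R. W. F. Lai, M. Swarnakar and I. K. Y. Woo. Leaky LWE: Learning with errors with semi-adaptive secret- and error-leakage. IACR Communications in Cryptology, 2025.
\bibitem{LMSS22} B. Li, D. Micciancio, M. Schultz and J. Sorrell. Securing approximate homomorphic encryption using differential privacy. CRYPTO 2022.
\bibitem{LBP25} M. Lou, G. Bresler and A. Pananjady. Efficient reductions from a Gaussian source with applications to statistical-computational tradeoffs. arXiv:2510.07250, 2025.
\bibitem{LPR13} V. Lyubashevsky, C. Peikert and O. Regev. A toolkit for Ring-LWE cryptography. EUROCRYPT 2013.
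\bibitem{MS25} D. Micciancio and A. Suhl. Simulation-secure threshold PKE from LWE with polynomial modulus. IACR Communications in Cryptology 1(4).
\bibitem{MTBH21} C. Mouchet, J. Troncoso-Pastoriza, J.-P. Bossuat and J.-P. Hubaux. Multiparty homomorphic encryption from ring-learning-with-errors. PoPETs 2021.
\bibitem{Ogi25} T. Ogilvie. IND-CPA-D and KR-D security with reduced noise from the HintLWE problem. IACR ePrint 2025/1618.
\bibitem{OT26} H. Okada and T. Takagi. Threshold FHE with short decryption shares without a semi-trusted server. IACR ePrint 2026/957.
\bibitem{PS24} A. Passel\`egue and D. Stehl\'e. Low communication threshold fully homomorphic encryption. ASIACRYPT 2024.
\bibitem{Pei10} C. Peikert. An efficient and parallel Gaussian sampler for lattices. CRYPTO 2010.
\bibitem{SW25} N. P. Smart and M. Walter. Error-simulatable sanitization for TFHE and applications. IACR ePrint 2025/275.
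\bibitem{SC95} L. A. Stefanski and J. R. Cook. Simulation-extrapolation: The measurement error jackknife. Journal of the American Statistical Association 90, 1995.
\bibitem{Val84} L. G. Valiant. Short monotone formulae for the majority function. Journal of Algorithms 5, 1984.
\bibitem{ZZLP25} G. Zyskind, D. Zarchy, M. Leibovich and C. Peikert. High-throughput universally composable threshold FHE decryption. ACM CCS 2025.
\end{thebibliography}

\end{document}
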